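\documentclass[reqno]{amsart}
\usepackage{amssymb,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Optimal zero-free regions and PNT]{De la Vall\'ee Poussin's zero-free region and error term are optimal for general $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$L$-functions, zero-free region, prime number theorem, functional equation}
\subjclass[2020]{11M41, 11M26, 11N05, 11F66}
\begin{document}
\begin{abstract}
We show that, in large degree, the standard analytic properties of $L$-functions allow no improvement in the shape of the classical zero-free region. We construct Euler products over the rational primes which obey the Ramanujan bound and the Sato--Tate law, and all of whose Langlands $L$-functions are entire and satisfy functional equations, also after twisting by Dirichlet characters of odd conductor. Nevertheless they have zeros arbitrarily high up along the curve $\sigma=1-a/\log t$, and the error term in their prime number theorem has maximal order $x\exp(-2\sqrt{a\log x})$. More generally, every sufficiently regular wider region $\sigma\ge1-\nu(t)$ with $\nu(t)\to0$ occurs, and the error term then has maximal order
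\[
x\exp(-\omega(x)),\qquad \omega(x)=\min_{t\ge1}\{\nu(t)\log x+\log t\}.
\]
\end{abstract}
\maketitle

\section{Introduction}
This paper asks how much can be proved about the zeros of an $L$-function near the $1$-line from Euler products and functional equations alone. Write $s=\sigma+it$. For a cuspidal automorphic $L$-function, the method of de la Vall\'ee Poussin gives a constant $c>0$, depending on the function, such that
\begin{equation}\label{classical}
L(s)\neq0\qquad\text{for}\qquad \sigma\ge1-\frac{c}{\log(|t|+3)}.
\end{equation}
This leads to a prime number theorem with error $O(x\exp(-c'\sqrt{\log x}))$; see \cite[Ch.~5]{IK}. For $\zeta(s)$ the region was widened by Littlewood and then by Korobov and Vinogradov. Recently a zero-free half-plane was obtained for Dirichlet $L$-functions \cite{OpenAI} and for finite-order Hecke $L$-functions \cite{Liu}, and a formalized proof of the Riemann hypothesis for Dirichlet $L$-functions was announced (see \cite{Banks}). For a general cusp form of degree two or more, however, \eqref{classical} is still the best known shape; see \cite{Sono} for a discussion.

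One might hope to go beyond \eqref{classical} by combining what is now known in degree one with the Ramanujan bound and with the functional equations of twists, symmetric powers and Rankin--Selberg products. We prove that in large degree this is impossible.

Let $d$ be even and let $G=\mathrm{USp}(d)$. Throughout, $r$ denotes a non-trivial irreducible representation of $G$, of dimension $n$, and $\chi$ denotes a primitive Dirichlet character of odd conductor $q$, the trivial character $\chi=1$ being allowed. Define $\mathfrak a\in\{0,1\}$ by $\chi(-1)=(-1)^{\mathfrak a}$. Given a matrix $A_p\in G$ for each odd prime $p$, put
\[
L(s,r,\chi)=\prod_{p>2}\det\bigl(1-\chi(p)r(A_p)p^{-s}\bigr)^{-1}\qquad(\sigma>1).
\]
We call $(A_p)$ a \emph{Langlands system of degree $d$} if for each $r$ there is a power of two $Q_r$ such that, for every $\chi$, the function
\[
\Lambda(s,r,\chi)=\Bigl(\frac{Q_rq^n}{\pi^n}\Bigr)^{s/2}\Gamma\Bigl(\frac{s+\mathfrak a}{2}\Bigr)^nL(s,r,\chi)
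\]
extends to an entire function of order at most one, and
\begin{equation}\label{FE}
\Lambda(s,r,\chi)=\varepsilon_{r,\chi}\Lambda(1-s,r,\bar\chi),\qquad
\varepsilon_{r,\chi}=\chi(Q_r)\Bigl(\frac{\tau(\chi)}{i^{\mathfrak a}\sqrt q}\Bigr)^{n}.
\end{equation}
Here $\tau(\chi)$ is the Gauss sum. These equations have the form predicted for a tempered cusp form on $\mathrm{GL}(d)$ with Sato--Tate group $G$, ramified only at $2$ and with trivial parameter at infinity. Each $L(s,r,\chi)$ belongs to the Selberg class and has a polynomial Euler product.

The standard representation satisfies $\St\otimes\St=1\oplus\Sym^2\oplus\Lambda^2_0$. The standard $L$-function of the system and its Rankin--Selberg square are therefore
\[
L_1(s)=L(s,\St,1),\qquad L_2(s)=\zeta(s)L(s,\Sym^2,1)L(s,\Lambda_0^2,1).
\]
The classical argument shows that both satisfy \eqref{classical}.

We call $\nu:[1,\infty)\to(0,1/160]$ \emph{admissible} if $v\mapsto\nu(e^v)$ is continuously differentiable, convex, and tends to $0$. We put $\nu(t)=\nu(1)$ for $0\le t<1$. Our main result is as follows.

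\begin{theorem}\label{th1}
There is an absolute constant $C_0$ with the following property. Let $d\ge4000$ be even, and let $\nu$ be an admissible function such that
\begin{equation}\label{nulower}
\nu(t)\ge\frac{C_0\log d}{d\log t}\qquad\text{for all large }t.
\end{equation}
Then there is a Langlands system of degree $d$ such that, for $j=1,2$,
\begin{enumerate}[label=\textup{(\roman*)}]
\item $L_j(s)\ne0$ for $\sigma\ge1-\nu(|t|)$;
\item $L_j(s)$ has a sequence of zeros $\beta+i\gamma$ with $\gamma\to\infty$ and $\beta=1-\nu(\gamma)+O(\gamma^{-1/2})$.
\end{enumerate}
Apart from $L(s,\St,1)$ and $L(s,\Sym^2,1)$, no $L(s,r,\chi)$ vanishes in $\sigma\ge79/80$.
\end{theorem}

We turn to the prime number theorem. The error terms attached to $L_1$ and $L_2$ are
\[
\Delta_1(x)=\frac{\psi_1(x)}{x},\qquad \Delta_2(x)=\frac{\psi_2(x)-x}{x},\qquad\text{where}\quad
\psi_j(x)=\sum_{\substack{p^m\le x\\p>2}}(\tr A_p^m)^j\log p .
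\]
Note that $\psi_2$ is a sum of non-negative terms. Put
\begin{equation}\label{omega}
\omega(x)=\min_{t\ge1}\{\nu(t)\log x+\log t\}.
\end{equation}
For $\zeta(s)$, Pintz \cite{Pintz}, improving on Ingham, showed that the zero-free region $\sigma\ge1-\nu(t)$ gives a relative error $O(\exp(-(1-\varepsilon)\omega(x)))$. The removal of $\varepsilon$ was taken up by Johnston \cite{Johnston} for the classical region and by Bellotti \cite{Bellotti} for the Korobov--Vinogradov region. In our systems the order $\exp(-\omega(x))$ is exact.

\begin{theorem}\label{th2}
The system in Theorem \ref{th1} can be chosen so that, in addition, the conjugacy classes of the $A_p$ are equidistributed for the Haar measure of $G$, and for $j=1,2$,
\[
\limsup_{x\to\infty}\Delta_j(x)e^{\omega(x)}=2,\qquad \liminf_{x\to\infty}\Delta_j(x)e^{\omega(x)}=-2 .
\]
\end{theorem}

These theorems apply in particular to regions of Korobov--Vinogradov shape. The narrowest case is the following.

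\begin{corollary}\label{cor}
Let $a>0$. For every sufficiently large even $d$ there is a Langlands system of degree $d$ such that, for $j=1,2$, the zeros $\beta+i\gamma$ of $L_j$ satisfy
\[
\liminf_{\gamma\to\infty}\,(1-\beta)\log\gamma=a,
\]
and $\Delta_j(x)$ is both $O(\exp(-2\sqrt{a\log x}))$ and $\Omega_\pm(\exp(-2\sqrt{a\log x}))$. Moreover Hoheisel's theorem fails: there is no $\theta<1$ for which $\psi_2(x+y)-\psi_2(x)\sim y$ uniformly in $x^\theta\le y\le x$.
\end{corollary}

\begin{remark}
We do not improve the zero-free region of any automorphic $L$-function, and our systems are not expected to be automorphic. The results show that an improvement of \eqref{classical} valid in all degrees must use more than the properties listed above. They say nothing about degree two, where the twisted functional equations are the hypotheses of converse theorems. We also give no bound for $Q_r$ in terms of $r$.
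\end{remark}

The closest earlier result is due to Diamond, Montgomery and Vorhauer \cite{DMV}, who showed that the classical region and error term are optimal for Beurling's generalized primes. Broucke \cite{Broucke} treats general regions in that setting. Those examples are not Euler products over the rational primes and are not required to have a functional equation. Euler products over the rational primes with prescribed zeros, again without a functional equation, were constructed by Seip \cite{Seip} and by Bochkov and Romanov \cite{BR}.

We place the zeros with a smoothed form of the device of \cite{DMV}. The main task is to obtain the functional equations while keeping the Euler product and these zeros. We draw $A_p$ from a perturbation of Haar measure which depends on a family $b$ of slowly varying functions of $\log p$. Each $L(s,r,\chi)$ then has a factor $f$ which continues to the left of the $1$-line. In large degree, $f$ is very close to a function with the required functional equation. The logarithm of their ratio defines a new family $b$, and a fixed point of this procedure is a Langlands system.

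\section{Background}
We fix the notation
\[
\delta=\tfrac1{80},\qquad \sigma_0=1-\delta,\qquad\sigma_1=1-2\delta .
\]
For a bounded continuous function $b$ on $[1,\infty)$ we write
\[
\widehat b(s)=\int_1^\infty b(u)e^{-(s-1)u}\,\frac{du}{u}\qquad(\sigma>1).
\]

\subsection{Sums over primes}
The only deep input is the following.

\begin{proposition}[{\cite[Th.~1.1]{OpenAI}}]\label{qrh}
No Dirichlet $L$-function has a zero with $\sigma>7/8$.
\end{proposition}

\begin{lemma}\label{primes}
For every character $\xi$ modulo $k$, every real $t$ and every $x\ge2$,
\[
\sum_{p\le x}\xi(p)p^{-it}\log p=\mathbf 1_{\xi\ \mathrm{principal}}\,\frac{x^{1-it}}{1-it}+O\bigl(x^{9/10}\log(k(|t|+3))\bigr).
\]
\end{lemma}
\begin{proof}
The primes dividing $k$ contribute $O(\log k)$, so we may assume that $\xi$ is primitive. By Proposition \ref{qrh} and the partial fraction expansion of $L'/L$,
\[
\frac{L'}{L}(s,\xi)+\frac{\mathbf 1_{\xi=1}}{s-1}\ll\log(k(|t|+3))\qquad(\sigma\ge0.89).
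\]
Apply Perron's formula to $-\frac{L'}{L}(z+it,\xi)$, truncated at a height $\asymp x$ which keeps away from the pole, and move the contour to $\Re z=0.89$. Proper prime powers contribute $O(x^{1/2})$.
\end{proof}

\subsection{A function with one rightmost zero}
Fix once and for all a smooth probability density $\phi$ supported on $[1,2]$, and put
\[
W(z)=\int\phi(v)e^{-zv}\,dv,\qquad g(v)=v\sum_{m\ge1}\frac{\phi^{*m}(v)}{m}.
\]
The sum is locally finite, so $g$ is smooth and non-negative, and $g(v)=0$ for $v\le1$. With $\phi=\mathbf 1_{[1,2]}$, the function $1-W$ is the one used in \cite{DMV}.

\begin{lemma}\label{renewal}
The function $1-W$ has a simple zero at $z=0$, and
\begin{equation}\label{logW}
\log(1-W(z))=-\int_1^\infty g(v)e^{-zv}\,\frac{dv}{v}\qquad(\Re z>0).
\end{equation}
The functions $g$ and $g'$ are bounded, and $g(v)\to1$ as $v\to\infty$.
\end{lemma}
\begin{proof}
We have $W(0)=1$, $W'(0)<0$, and $|W(z)|<1$ for $\Re z\ge0$, $z\neq0$. Expanding the logarithm gives \eqref{logW}. Hence $g$ has Laplace transform $-W'/(1-W)$. Since $W$ and $W'$ decay rapidly in vertical strips, there is $c>0$ such that the only pole of this transform in $\Re z\ge-c$ is at $0$, with residue $1$. Inverting and moving the line to $\Re z=-c$, we find that $g(v)-1$ and $g'(v)$ are $O(e^{-cv})$.
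\end{proof}

\subsection{Functional equations}
The next lemma reverses the usual derivation of the approximate functional equation \cite[\S5.2]{IK}. We use the kernel
\[
J(w)=\frac{K_{w/2}(2)}{K_0(2)}\Bigl(\frac{\sinh w}{w}\Bigr)^3,\qquad 2K_w(2)=\int_0^\infty e^{-y-1/y}y^{w-1}\,dy .
\]
It is entire, even, real on the real axis and bounded in vertical strips, and $J(0)=1$.

\begin{lemma}\label{symm}
Let $n\ge1$, $\mathfrak a\in\{0,1\}$ and $\mathcal G(s)=X^s\Gamma((s+\mathfrak a)/2)^n$, where $X$ is sufficiently large in terms of $n$. Let $f$ be holomorphic for $\sigma\ge\sigma_1$ and satisfy $|f(s)|\le M|s|^B$ there, with $0\le B\le n$. Define
\[
I_f(s)=\frac1{2\pi i}\int_{\Re z=c}\mathcal G(z)f(z)\frac{J(z-s)^n}{z-s}\,dz\qquad(c>\sigma,\ c\ge\sigma_1).
\]
Then $I_f$ is entire and bounded in vertical strips, and for $\sigma\ge\sigma_0$,
\begin{equation}\label{symmbound}
\Bigl|\frac{I_f(s)}{\mathcal G(s)}-f(s)\Bigr|+\Bigl|\frac{I_f(1-s)}{\mathcal G(s)}\Bigr|\ll_n MX^{-\delta}e^{-\sigma}|s|^{B-n\delta/2}.
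\end{equation}
\end{lemma}
\begin{proof}
The integral converges absolutely and does not depend on $c$, which gives the first two assertions.

Let $w=u+iv$ with $u\ge\delta$. Rotating the path of integration to the ray $\arg y=\arg w$ gives
\[
2|K_{w/2}(2)|\le e^{-(v\arg w)/2}\,\Gamma(u/2)\,(|w|/u)^{u/2}.
\]
Since $0\le\pi|v|/2-v\arg w\le u$, this and Stirling's formula yield
\begin{equation}\label{stirling}
\begin{aligned}
|J(w)|&\le e^{O(u)}|w|^{u/2-3}e^{-\pi|v|/4},\\
|\Gamma((w+\mathfrak a)/2)|&=e^{O(u)}|w|^{(u+\mathfrak a-1)/2}e^{-\pi|v|/4}.
\end{aligned}
\end{equation}
Now let $\sigma\ge\sigma_0$. In $I_f(s)$ we move the line to $\Re z=\sigma_1$, which produces the residue $\mathcal G(s)f(s)$. In $I_f(1-s)$ we take $c=\sigma_1$ directly. Thus each term on the left of \eqref{symmbound} is at most
\begin{equation}\label{symmint}
MX^{\sigma_1-\sigma}\int_{\Re z=\sigma_1}\Phi^n\,\frac{|z|^B}{|w|}\,|dz|,\qquad
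\Phi=\Bigl|\frac{\Gamma((z+\mathfrak a)/2)J(w)}{\Gamma((s+\mathfrak a)/2)}\Bigr|,
\end{equation}
with $w=s-z$ for the first term and $w=s+z-1$ for the second.

In both cases $\max(\delta,\sigma-1)\le\Re w\le\sigma$. Also $|z|$ and $|s|$ differ by at most $|w|+1$, so $(|z|/|s|)^{\pm1}\ll|w|$. Put $Y=|\Im z|+|\Im w|-|t|\ge0$. Then $|w|\le2|s|+Y$, and hence
\[
(|w|/|s|)^{(\sigma-\sigma_0)/2}\le2^\sigma e^{Y/4}.
\]
It follows from \eqref{stirling} that
\begin{align*}
\Phi&\le e^{O(\sigma)}e^{-\pi Y/4}|w|^{\sigma_0/2-3}
\Bigl(\frac{|w|}{|s|}\Bigr)^{(\sigma-\sigma_0)/2}\Bigl(\frac{|z|}{|s|}\Bigr)^{(\sigma_1+\mathfrak a-1)/2}|s|^{-\delta/2}\\
&\le e^{O(\sigma)}|w|^{-2}|s|^{-\delta/2}.
\end{align*}
As $|z|^B\ll_n|s|^B|w|^n$, the integral in \eqref{symmint} is at most $C^\sigma|s|^{B-n\delta/2}$ for some $C=C(n)$. This proves \eqref{symmbound} for $X\ge eC$.
\end{proof}

\subsection{Perturbations of Haar measure}
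Let $\theta_r$ be the character of $r$. It is real, and $\dim r\ge d$. Fix a bi-invariant Riemannian metric on $G$ and let $\mu$ be the Haar probability measure. For a real sequence $m=(m_r)$ put $\|m\|=\sum_r|m_r|\,\|\theta_r\|_{C^2}$. The following is an instance of Moser's method \cite{Moser}.

\begin{lemma}\label{moser}
Fix $M>0$. To each real sequence $m$ with $\sum_r|m_r|\dim r\le1/2$ and $\|m\|\le M$ one can attach a continuous map $T_m:G\to G$ in such a way that, for all $r$ and all $U\in G$,
\[
\int_G\theta_r\circ T_m\,d\mu=m_r,\qquad \operatorname{dist}(T_m(U),T_{m'}(U))\ll_{d,M}\|m-m'\|.
\]
\end{lemma}
\begin{proof}
We have $\operatorname{div}\nabla\theta_r=-c_r\theta_r$ with $c_r\gg_d1$. For $0\le y\le1$ put
\[
\varrho_y=1+y\sum_rm_r\theta_r\ge\frac12,\qquad Z_y=\frac1{\varrho_y}\sum_r\frac{m_r}{c_r}\nabla\theta_r .
\]
The vector fields $Z_y$ are bounded in $C^1$, and $\partial_y\varrho_y+\operatorname{div}(\varrho_yZ_y)=0$. By Liouville's formula, the time-one map $T_m$ of their flow carries $\mu$ to $\varrho_1\mu$. The first assertion follows from the orthogonality of characters. Replacing $m$ by $m'$ changes $Z_y$ by $O(\|m-m'\|)$ uniformly, so the second follows from Gronwall's inequality.
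\end{proof}

\section{Proof of Theorem \ref{th1}}
From now on implied constants may depend on $d$ and $\nu$, and on $r$ where indicated. They never depend on $\chi$, on the family $b$ introduced below, or on the numbers $Q_r$, which are chosen last.

\subsection{The zeros}
Put $F(v)=\nu(e^v)$. Since $F$ is positive, convex and tends to $0$, its derivative is negative and tends to $0$. From \eqref{omega} we see that
\begin{equation}\label{omegasize}
\omega(x)\to\infty,\qquad\omega(x)=o(\log x).
\end{equation}
For a sequence $\gamma_1<\gamma_2<\cdots$ define
\begin{gather*}
\beta_k=1-\nu(\gamma_k)-3\gamma_k^{-1/2},\qquad\rho_k=\beta_k+i\gamma_k,\qquad\ell_k=\frac{d}{16}\log\gamma_k,\\
x_k=\exp\Bigl(\frac{-1}{F'(\log\gamma_k)}\Bigr),\qquad\lambda_k(x)=\frac{x^{-\nu(\gamma_k)}}{\gamma_k}\,e^{\omega(x)}.
\end{gather*}
Then $\lambda_k(x)\le1$ for all $x\ge1$, and $\lambda_k(x_k)=1$ by convexity. Let $D=\log(16d^2\sup g)$. We choose the sequence inductively so that the following hold.
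\begin{enumerate}[label=(\alph*)]
\item $\gamma_1$ is sufficiently large in terms of $d$ and $\nu$, and $\gamma_{k+1}\ge\gamma_k^2$.
\item $\log x_k\le(\log\gamma_k)^3$.
\item $\nu(\gamma_k)\ell_k\ge D$ and $\nu(\gamma_k)\ell_{k+1}\ge D+k$.
\item There are numbers $1=y_0<y_1<\cdots$ tending to infinity such that $\lambda_k(x)\le2^{-k}$ unless $y_{k-1}<x\le y_k$.
\end{enumerate}
Condition (b) can be met with $\gamma_k$ arbitrarily large, since otherwise $F(v)\le v^{-2}$ for all large $v$, contrary to \eqref{nulower}. The first part of (c) follows from \eqref{nulower} if $C_0$ is a large enough absolute constant. For (d), we have $\lambda_k\le2^{-k}$ on $[1,y_{k-1}]$ once $\gamma_k$ is large, and $y_k$ then exists because $\lambda_k(x)\to0$ as $x\to\infty$, by \eqref{omegasize}.

Define
\begin{align}
H(s)&=\prod_{k\ge1}\bigl(1-W(\ell_k(s-\rho_k))\bigr)\bigl(1-W(\ell_k(s-\bar\rho_k))\bigr),\notag\\
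h(u)&=-2\Re\sum_{k\ge1}e^{(\rho_k-1)u}g(u/\ell_k).\label{defh}
\end{align}
Let $\mathcal R$ be the region $\sigma\ge1-\nu(|t|)$. Let $\mathcal D$ be the half-plane $\sigma\ge\sigma_0$ with the sets
\begin{equation}\label{notches}
\bigl\{s:\ \sigma<\beta_k+\gamma_k^{-1/2},\ \bigl||t|-\gamma_k\bigr|<\gamma_k^{1/2}\bigr\}\qquad(k\ge1)
\end{equation}
removed.

\begin{lemma}\label{model}
The following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $|h(u)|\le1/(4d^2)$ and $h'(u)\ll e^{u/40}$. For $\sigma>1$ we have $H(s)=\exp\widehat h(s)$.
\item $H$ is entire, and $H(s)\ll|s|^{d/320}$ for $\sigma\ge\sigma_1$.
\item $|H(s)|\gg|s|^{-1/2}$ on $\mathcal D$, and $|H(s)|\gg1/\gamma_k$ on the circle $|s-\rho_k|=1/\gamma_k$.
\item If $s\in\mathcal R$, then the closed disc with centre $s$ and radius $\frac\delta4|s|^{-1/2}$ lies in $\mathcal D$.
\end{enumerate}
\end{lemma}
\begin{proof}
The $k$-th term of \eqref{defh} vanishes for $u\le\ell_k$. If $\ell_K\le u<\ell_{K+1}$, then by (c) the sum of the absolute values of the terms of $h(u)$ is at most
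\[
2(\sup g)\Bigl(e^{-D}+\sum_{k<K}e^{-D-k}\Bigr)\le\frac1{4d^2}.
\]
Also $h'(u)\ll\sum_{k\le K}\gamma_k\ll e^{16u/d}$. Applying \eqref{logW} to each factor of $H$, with $v=u/\ell_k$, completes the proof of (i).

Let $\sigma\ge\sigma_1$. Then $|W(\ell_k(s-\rho_k))|\le e^{4\delta\ell_k}=\gamma_k^{d/320}$. If also $|t-\gamma_k|\ge\gamma_k^{1/2}$, then integrating by parts $d$ times improves this to $O(\gamma_k^{d/320-d/2})$, which is at most $1/\gamma_k$. The same holds for the conjugate factors. Further integrations by parts show that the product converges locally uniformly in $\mathbb C$. So the product of the factors of $H(s)$ has modulus between $1/2$ and $2$, once we omit the factor, if there is one, whose ordinate $\pm\gamma_k$ is at distance less than $\gamma_k^{1/2}$ from $t$. This gives (ii).

If $s\in\mathcal D$, then the omitted factor has $\sigma-\beta_k\ge\gamma_k^{-1/2}$, so its modulus is at least $1-\exp(-\gamma_k^{-1/2})\gg|s|^{-1/2}$. On the circle in (iii) we use instead that the zero of $1-W$ at $0$ is simple. This proves (iii).

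The disc in (iv) lies in $\sigma\ge\sigma_0$ because $\nu\le\delta/2$. Suppose that it meets the $k$-th set \eqref{notches}. Then $||t|-\gamma_k|\le2\gamma_k^{1/2}$, and its radius is at most $\gamma_k^{-1/2}$. Since $F'\to0$ and $\gamma_1$ is large, we have $\nu(|t|)\le\nu(\gamma_k)+\gamma_k^{-1/2}$. Hence $\sigma\ge\beta_k+2\gamma_k^{-1/2}$, a contradiction.
\end{proof}

We call a pair $(r,\chi)$ \emph{exceptional} if $\chi=1$ and $r\in\{\St,\Sym^2\}$. For such pairs put
\[
h_{r,\chi}=h,\qquad H_{r,\chi}=H,\qquad\mathcal D_{r,\chi}=\mathcal D.
\]
For all other pairs put $h_{r,\chi}=0$ and $H_{r,\chi}=1$, and let $\mathcal D_{r,\chi}$ be the half-plane $\sigma\ge\sigma_0$.

\subsection{The Euler products}
List the representations as $r_1,r_2,\dots$ and put $\eta_{r_i}=2^{-i-3}/\|\theta_{r_i}\|_{C^2}$. Let $\mathcal B$ be the set of families $b=(b_{r,\chi})$ of functions $[1,\infty)\to\mathbb C$ such that
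\[
b_{r,\bar\chi}=\overline{b_{r,\chi}},\qquad|b_{r,\chi}(u)|\le\eta_rq^{-3},\qquad|b_{r,\chi}(u)-b_{r,\chi}(u')|\le\eta_rq^{-3}|u-u'| .
\]
We give $\mathcal B$ the topology of locally uniform convergence in each coordinate. By the theorems of Arzel\`a--Ascoli and Tychonoff, it is a compact convex subset of a Fr\'echet space.

For $b\in\mathcal B$ and an odd prime $p$, define the real sequence $m(p)$ by
\[
m_r(p)=h_{r,1}(\log p)+\sum_\chi\bar\chi(p)b_{r,\chi}(\log p).
\]
We have $\sum_\chi q^{-3}<2$ and $\dim\St+\dim\Sym^2\le d^2$. So Lemma \ref{model}(i) shows that $\sum_r|m_r(p)|\dim r\le1/2$ and $\|m(p)\|\ll1$. Given elements $U_p\in G$, we may therefore put
\[
A_p=A_p(b)=T_{m(p)}(U_p).
\]
By dominated convergence and Lemma \ref{moser}, each $A_p$ is a continuous function of $b$. Write $\mathcal L=\log(q(|t|+3))$.

\begin{lemma}\label{random}
The $U_p$ can be chosen so that, for all $b\in\mathcal B$, all $r$ and $\chi$, all real $t$ and all $x\ge e$,
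\begin{equation}\label{primesum}
\sum_{2<p\le x}\theta_r(A_p)\chi(p)p^{-it}\log p=\int_1^{\log x}(h_{r,\chi}+b_{r,\chi})(u)\,e^{(1-it)u}\,du+O_r(x^{37/40}\mathcal L).
\end{equation}
\end{lemma}
\begin{proof}
First replace $\theta_r(A_p)$ by $m_r(p)$. For a primitive character $\chi'$ of conductor $q'$, the character $\chi\bar\chi'$ modulo $qq'$ is principal only when $\chi'=\chi$. We apply Lemma \ref{primes} and partial summation to each term of $m_r(p)$. This gives the main term of \eqref{primesum}. The error is $O(x^{9/10+1/40}\mathcal L)$ from $h_{r,1}$, and $O(q'^{-3}x^{9/10}(\mathcal L+\log q'))$ from $b_{r,\chi'}$. The latter can be summed over $\chi'$. It remains to arrange that
\[
S(b,r,\chi,t,x):=\sum_{2<p\le x}\bigl(\theta_r(A_p)-m_r(p)\bigr)\chi(p)p^{-it}\log p\ll_rx^{9/10}\mathcal L,
\]
and here we may assume that $x\ge3$ is an integer.

The functions $q^3b_{r_i,\chi}/\eta_{r_i}$ are bounded by $1$ and are $1$-Lipschitz. Consider the $O(x^{1/5}\log x)$ of them with $i\le\log x$ and $q\le x^{1/10}$. Record their values, to precision $x^{-1/10}$, on a grid of spacing $x^{-1/10}$ in $[1,\log x]$. This divides $\mathcal B$ into $\exp(O(x^{3/10}\log^3x))$ classes. Let $\mathcal N_x$ contain one element of each class. If $b$ and $b'$ lie in the same class, then for $p\le x$ the corresponding sequences satisfy
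\[
\|m(p)-m'(p)\|\ll x^{-1/10}+\sum_{i>\log x}2^{-i}+\sum_{q>x^{1/10}}q^{-2}\ll x^{-1/10}.
\]
By Lemma \ref{moser}, replacing $b$ by $b'$ changes $S$ by $O_r(x^{9/10})$. Moving $t$ by at most $1/x$ changes $S$ by $O_r(\log x)$. So it is enough to treat $b\in\mathcal N_x$ and $t\in x^{-1}\mathbb Z$.

Choose the $U_p$ independently with law $\mu$. For fixed $b$, the terms of $S$ are independent, are bounded by $2(\dim r)\log x$, and have mean zero by Lemma \ref{moser}. By Hoeffding's inequality, the probability that
\[
|S(b,r_i,\chi,t,x)|>C\,i\,(\dim r_i)\,x^{9/10}\mathcal L
\]
is at most
\[
4\exp\Bigl(-cC^2\,\frac{i^2x^{4/5}\mathcal L^2}{\log^2x}\Bigr)\le4\exp\bigl(-c'C^2(i+x^{1/2}+\mathcal L)\bigr),
\]
where $c,c'>0$ are absolute. Since $\log|\mathcal N_x|\ll x^{1/2}$, the sum of these probabilities over all $x$, $b\in\mathcal N_x$, $i$, $\chi$ and $t\in x^{-1}\mathbb Z$ is less than $1$ when $C$ is large.
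\end{proof}

We fix such a choice of the $U_p$.

\begin{lemma}\label{factor}
For every $b\in\mathcal B$ and every pair $(r,\chi)$ there is a function $E_{r,\chi}$, holomorphic for $\sigma>37/40$, such that
\begin{equation}\label{factorization}
L(s,r,\chi)=f_{r,\chi}(s)\exp\widehat b_{r,\chi}(s)\quad(\sigma>1),\qquad\text{where}\quad f_{r,\chi}=H_{r,\chi}\exp E_{r,\chi}.
\end{equation}
For $\sigma\ge\sigma_1$ we have $E_{r,\chi}(s)\ll_r\mathcal L^{1/2}$, and $E_{r,\chi}(s)$ depends continuously on $b$.
\end{lemma}
\begin{proof}
For $j\ge1$ put
\[
E^{(j)}(s)=\sum_{e^j<p\le e^{j+1}}\frac{\theta_r(A_p)\chi(p)}{p^s}-\int_j^{j+1}(h_{r,\chi}+b_{r,\chi})(u)\,e^{-(s-1)u}\,\frac{du}{u}.
\]
By Lemma \ref{model}(i), the identity \eqref{factorization} holds with
\[
E_{r,\chi}(s)=\sum_{j\ge1}E^{(j)}(s)+\sum_{p>2}\sum_{k\ge2}\frac{\theta_r(A_p^k)\chi(p^k)}{kp^{ks}} .
\]
The double sum converges absolutely and is $O_r(1)$ for $\sigma\ge3/4$. Trivially $E^{(j)}(s)\ll_re^{j(1-\sigma)}$. On the other hand, \eqref{primesum} and partial summation with the monotone weight $x^{-\sigma}/\log x$ give $E^{(j)}(s)\ll_re^{j(37/40-\sigma)}\mathcal L$. This proves the holomorphy. For $\sigma\ge\sigma_1=39/40$, the geometric mean of the two bounds gives
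\[
E^{(j)}(s)\ll_re^{-j/80}\mathcal L^{1/2}.
\]
This proves the estimate. It also shows that the series converge uniformly in $b$, and each of their terms is continuous in $b$.
\end{proof}

In particular $\exp(\pm E_{r,\chi}(s))\ll_r(q|s|)^{1/2}$ for $\sigma\ge\sigma_1$. By Lemma \ref{model},
\begin{equation}\label{fbounds}
\begin{aligned}
f_{r,\chi}(s)&\ll_rq^{1/2}|s|^{d/320+1/2}&&(\sigma\ge\sigma_1),\\
1/f_{r,\chi}(s)&\ll_rq^{1/2}|s|&&(s\in\mathcal D_{r,\chi}).
\end{aligned}
\end{equation}

\subsection{The fixed point}
For each $r$ let $Q_r$ be a large power of two. Apply Lemma \ref{symm} with $n=\dim r$, $B=d/320+1/2$ and $X=(Q_rq^n/\pi^n)^{1/2}$. Note that $\mathcal G$ is the same for $\chi$ and $\bar\chi$. Define
\[
\Xi_{r,\chi}(s)=I_{f_{r,\chi}}(s)+\varepsilon_{r,\chi}I_{f_{r,\bar\chi}}(1-s),\qquad
R_{r,\chi}(s)=\frac{\Xi_{r,\chi}(s)}{\mathcal G(s)}-f_{r,\chi}(s).
\]
The function $\Xi_{r,\chi}$ is entire. Since $\varepsilon_{r,\bar\chi}=\overline{\varepsilon_{r,\chi}}=1/\varepsilon_{r,\chi}$, it satisfies
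\begin{equation}\label{XiFE}
\Xi_{r,\chi}(s)=\varepsilon_{r,\chi}\,\Xi_{r,\bar\chi}(1-s).
\end{equation}
As $n\ge d\ge4000$, we have $n\delta/2\ge25$ and $B-n\delta/2\le-12$. So \eqref{symmbound} and \eqref{fbounds} give
\begin{equation}\label{Rbound}
R_{r,\chi}(s)\ll_rQ_r^{-1/160}q^{-24}e^{-\sigma}|s|^{-12}\qquad(\sigma\ge\sigma_0).
\end{equation}
If $Q_r$ is large enough in terms of $r$, then $|R_{r,\chi}/f_{r,\chi}|\le1/2$ on $\mathcal D_{r,\chi}$, for all $\chi$ and $b$. There we define, with the principal branch,
\[
V_{r,\chi}(s)=\log\Bigl(1+\frac{R_{r,\chi}(s)}{f_{r,\chi}(s)}\Bigr)\ll_rQ_r^{-1/160}q^{-3}e^{-\sigma}|s|^{-11}.
\]
By Lemma \ref{model}(iv) and Cauchy's estimate,
\begin{equation}\label{Vbound}
V_{r,\chi}'(s)\ll_rQ_r^{-1/160}q^{-3}e^{-\sigma}|s|^{-10}\qquad(s\in\mathcal R).
\end{equation}
For real $u$ put
\begin{equation}\label{newb}
b^*_{r,\chi}(u)=-\frac1{2\pi i}\int_{\Re z=1}V'_{r,\chi}(z)e^{(z-1)u}\,dz .
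\end{equation}

\begin{lemma}\label{selfmap}
The function $b^*_{r,\chi}$ vanishes for $u\le1$, and $\widehat{b^*_{r,\chi}}(s)=V_{r,\chi}(s)$ for $\sigma>1$. If each $Q_r$ is large enough in terms of $r$, then $b\mapsto b^*$ is a continuous map from $\mathcal B$ to itself.
\end{lemma}
\begin{proof}
We drop the indices. For $u\le1$, moving the line in \eqref{newb} to the right and using \eqref{Vbound} gives $b^*(u)=0$. For $\sigma>1$, the theorems of Fubini and Cauchy give
\[
\int_0^\infty b^*(u)e^{-(s-1)u}\,du=-\frac1{2\pi i}\int_{\Re z=1}\frac{V'(z)}{s-z}\,dz=-V'(s).
\]
So $\widehat{b^*}$ and $V$ have the same derivative. Both tend to $0$ as $\sigma\to\infty$, so they are equal.

By \eqref{Vbound}, $b^*$ and its derivative are $O_r(Q_r^{-1/160}q^{-3})$. We fix $Q_r$ so large that this is at most $\eta_rq^{-3}$. The characters $\theta_r$ are real, so $f_{r,\bar\chi}(\bar s)=\overline{f_{r,\chi}(s)}$. This symmetry passes to $\Xi$, $R$ and $V$, and it gives $b^*_{r,\bar\chi}=\overline{b^*_{r,\chi}}$. Hence $b^*\in\mathcal B$.

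Finally, take a convergent sequence in $\mathcal B$. By Lemma \ref{factor}, the corresponding functions $f$ converge pointwise on $\sigma\ge\sigma_1$. All our bounds are uniform in $b$. So dominated convergence gives in turn the pointwise convergence of $\Xi$, of $V$, and of $V'$ through Cauchy's formula. It then gives the uniform convergence of each coordinate of $b^*$.
\end{proof}

\subsection{Conclusion}
By the Schauder--Tychonoff theorem there is $b\in\mathcal B$ with $b^*=b$. We take $A_p=A_p(b)$. By \eqref{factorization} and Lemma \ref{selfmap}, for $\sigma>1$,
\begin{equation}\label{final}
L(s,r,\chi)=f_{r,\chi}(s)e^{V_{r,\chi}(s)}=f_{r,\chi}(s)+R_{r,\chi}(s)=\frac{\Xi_{r,\chi}(s)}{\mathcal G(s)}.
\end{equation}
Thus $\Lambda(s,r,\chi)=\Xi_{r,\chi}(s)$ is entire, and \eqref{XiFE} is the functional equation \eqref{FE}. For each fixed pair $(r,\chi)$, this function is bounded in vertical strips, and it is bounded by a multiple of $|\mathcal G(s)||s|^B$ for $\sigma\ge\sigma_0$. By \eqref{FE} it therefore has order at most one. Hence $(A_p)$ is a Langlands system.

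Since $|R_{r,\chi}|\le|f_{r,\chi}|/2$ and $f_{r,\chi}\ne0$ on $\mathcal D_{r,\chi}$, the function $L(s,r,\chi)$ has no zero there. This proves the last assertion of the theorem. As $\mathcal R\subset\mathcal D$, it also proves (i), the factor $\zeta(s)$ of $L_2(s)$ being covered by Proposition \ref{qrh}.

Let $(r,1)$ be exceptional. Then $f_{r,1}(\rho_k)=0$. On the circle $|s-\rho_k|=1/\gamma_k$ we have $|f_{r,1}|\gg\gamma_k^{-3/2}$ by Lemmas \ref{model}(iii) and \ref{factor}, while $R_{r,1}\ll\gamma_k^{-12}$ by \eqref{Rbound}. By Rouch\'e's theorem, $L(s,r,1)$ has a zero within $1/\gamma_k$ of $\rho_k$ for all large $k$. Since $\nu'$ is bounded, this proves (ii). \qed

\section{Proof of Theorem \ref{th2}}
We keep the system just constructed, and put $\vartheta_r(x)=\sum_{2<p\le x}\theta_r(A_p)\log p$. By \eqref{primesum},
\begin{equation}\label{theta}
\vartheta_r(x)=\int_1^{\log x}h_{r,1}(u)e^u\,du+\int_1^{\log x}b_{r,1}(u)e^u\,du+O_r(x^{37/40}).
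\end{equation}
By Lemma \ref{primes} and the decomposition of $\St\otimes\St$,
\begin{equation}\label{psitheta}
\psi_1(x)=\vartheta_{\St}(x)+O(x^{1/2}),\qquad
\psi_2(x)=x+\vartheta_{\Sym^2}(x)+\vartheta_{\Lambda^2_0}(x)+O(x^{9/10}).
\end{equation}
All these error terms are $o(xe^{-\omega(x)})$, by \eqref{omegasize}.

Consider the second integral in \eqref{theta}. We insert \eqref{newb}, extend the range of $u$ to $-\infty$, and move the contour to the boundary of $\mathcal R$. By \eqref{Vbound},
\[
\int_1^{\log x}b_{r,1}(u)e^u\,du=-\frac1{2\pi i}\int_{\partial\mathcal R}V'_{r,1}(s)\frac{x^s}{s}\,ds
\ll_rxe^{-\omega(x)}\int_0^\infty\frac{x^{-\nu(t)}e^{\omega(x)}}{(1+t)^{11}}\,dt .
\]
The numerator in the last integral is at most $1+t$, and for each fixed $t$ it tends to $0$ as $x\to\infty$. By dominated convergence, this contribution is $o(xe^{-\omega(x)})$.

The first integral in \eqref{theta} is present only for $r=\St$ and $r=\Sym^2$. Integrating by parts and using Lemma \ref{renewal}, we get
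\[
\int_1^{\log x}e^{\rho_ku}g(u/\ell_k)\,du=\frac{x^{\rho_k}}{\rho_k}\Bigl(g\Bigl(\frac{\log x}{\ell_k}\Bigr)+O\Bigl(\frac1{\ell_k}\Bigr)\Bigr),
\qquad\Bigl|\frac{x^{\rho_k}}{\rho_k}\Bigr|\le\lambda_k(x)\,xe^{-\omega(x)}.
\]
Define $K=K(x)$ by $y_{K-1}<x\le y_K$. By (d) and dominated convergence, $\sum_{k\ne K}\lambda_k(x)\to0$. If $\gamma_K\ge e^{2\omega(x)}$, then $\lambda_K(x)\le e^{-\omega(x)}=o(1)$ as well. Otherwise $\ell_K\ll\omega(x)=o(\log x)$, so that $g(\log x/\ell_K)=1+o(1)$. In both cases we obtain, for $j=1,2$,
\begin{equation}\label{asymp}
\Delta_j(x)=-2\Re\frac{x^{\rho_K-1}}{\rho_K}+o\bigl(e^{-\omega(x)}\bigr).
\end{equation}
Since $\lambda_K(x)\le1$, this gives $|\Delta_j(x)|\le(2+o(1))e^{-\omega(x)}$.

Now let $x_k\le x\le x_ke^{2\pi/\gamma_k}$ with $k\to\infty$. Then $x\to\infty$, because $F'\to0$. We have $0\le\omega(x)-\omega(x_k)\le2\pi/\gamma_k$, so $\lambda_k(x)\to1$, and therefore $K=k$. By (b) we have $\gamma_k^{-1/2}\log x\to0$, whence
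\[
\Bigl|\frac{x^{\rho_k-1}}{\rho_k}\Bigr|=(1+o(1))e^{-\omega(x)}.
\]
The argument of $x^{\rho_k}$ takes every value modulo $2\pi$ on this interval. So \eqref{asymp} gives the two limits $\pm2$.

We have shown in particular that $\vartheta_r(x)=o(x)$ for every $r$. By the Peter--Weyl theorem and partial summation, the conjugacy classes of the $A_p$ are equidistributed. \qed

\section{Proof of Corollary \ref{cor}}
Let $F(v)=a/v$ for $v\ge320a$, and continue $F$ to $[0,320a]$ along its tangent line. Then $\nu(t)=F(\log t)$ is admissible, and $\omega(x)=2\sqrt{a\log x}$ for large $x$. Condition \eqref{nulower} holds once $C_0(\log d)/d\le a$. The statements about the zeros and about $\Delta_j$ now follow from Theorems \ref{th1} and \ref{th2}.

For the last statement, let $\theta<1$. Fix $v\ge2$ so large that
\[
g(v)>\frac12,\qquad 1-\frac{16}{dv}>\max\Bigl(\theta,\frac{37}{40}\Bigr).
\]
For large $k$, choose $x$ with $\gamma_k\log x\in2\pi\mathbb Z$ and $|\log x-v\ell_k|\le\pi/\gamma_k$, and put $y=x/\gamma_k$. Then $x^\theta\le y\le x$ and $x^{37/40}=o(y)$.

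Let $\log x\le u\le\log(x+y)$, and consider the terms of \eqref{defh}. As $\nu(\gamma_k)\ell_k=ad/16$, condition (c) gives $\ell_{k+1}/\ell_k\to\infty$, so the terms with index greater than $k$ vanish. The term with index $i<k$ is $O(e^{-i})$ by (c), and it tends to $0$ for fixed $i$ as $k\to\infty$. These terms therefore contribute $o(1)$. In the $k$-th term we have $\cos(\gamma_ku)\ge1/2$ and $(1-\beta_k)u\to adv/16$. Hence
\[
h(u)\le-\tfrac12e^{-adv/16}+o(1).
\]
Also $b_{r,1}(u)\to0$ for each $r$, by \eqref{newb} and the Riemann--Lebesgue lemma. From \eqref{theta} and \eqref{psitheta} we conclude that
\[
\psi_2(x+y)-\psi_2(x)\le\bigl(1-\tfrac12e^{-adv/16}+o(1)\bigr)y,
\]
which completes the proof. \qed

\end{document}
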